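\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{example}{Example}

\renewcommand{\theenumi}{\roman{enumi}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\NNN{{\mathcal N}}
\def\WWW{{\mathcal W}}
\def\EEE{{\mathcal E}}
\def\CCC{{\mathcal C}}
\def\HHH{{\mathcal H}}
\def\Hb{\overline H}
\def\eps{\varepsilon}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{CW Type of Spaces of Cell-Like Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact Hilbert cube manifold. The homeomorphism group $H(M)$ is an absolute neighbourhood
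retract (ANR) by theorems of S.~Ferry and H.~Toru\'nczyk, and its closure $\Hb(M)$ in the space of self-maps of $M$
consists of the cell-like maps.

We prove that $\Hb(M)$ is never an ANR, and that its elements cannot be approximated by homeomorphisms
in a continuous way. Both statements also hold for every compact manifold of dimension at least $12$.

If $M$ is the product of the circle and the Hilbert cube, then $\Hb(M)$ does not even have the homotopy type of a
CW complex. The inclusion $H(M)\to\Hb(M)$ is then a weak homotopy equivalence but not a homotopy equivalence.

The obstruction is a class in $K$-theory which vanishes on all polyhedral families of cell-like maps
but not on a certain compact family. The same construction yields a completely regular map with manifold fibres
that is not a Hurewicz fibration.
\end{abstract}

\maketitle

\section*{Introduction}

For a compact metric space $M$ let $M^M$ be the space of self-maps with the supremum metric. We consider
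three subspaces: the homeomorphism group $H(M)$, its closure $\Hb(M)$, and the space $\CE(M)$ of cell-like maps.

If $M$ is an ANR then so is $M^M$, by a classical theorem of Kuratowski, and $\Hb(M)\subset\CE(M)$.
Equality holds for Hilbert cube manifolds (Chapman \cite{chapman}) and for closed manifolds of dimension at least five
(Siebenmann \cite{siebenmann}). \v Cernavski\u\i\ \cite{cernavskii} and Edwards and Kirby \cite{edwards-kirby}
proved that $H(M)$ is locally contractible for a compact manifold $M$. For a compact Hilbert cube manifold,
Ferry \cite{ferry} and Toru\'nczyk \cite{torunczyk} proved that it is an ANR.

Less is known about the closure. Haver \cite{haver} showed that for a compact manifold $M$ the space $\Hb(M)$ is
homogeneous and weakly locally contractible, and that it is locally contractible if $M$ is a closed surface.
Hughes \cite{hughes} established local $k$-connectedness, for every $k$, of spaces of approximate fibrations
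on Hilbert cube manifolds. Two questions accompany the homeomorphism group problem in the lists of
Geoghegan \cite{geoghegan} and West \cite{west}. Is $\Hb(M)$ an ANR? Is there, for each $\eps>0$, a map
$\Hb(M)\to H(M)$ which moves no point by more than $\eps$? The Hilbert cube case is a natural test for both,
since there the group itself is understood.

We answer both questions in the negative, for all compact Hilbert cube manifolds and for all compact manifolds
of dimension at least $12$.

No polyhedral family can detect this. Let $\NNN_\delta$ be the open $\delta$-neighbourhood of $H(M)$ in $M^M$.
Then $\Hb(M)$ is the limit of the inverse sequence of ANRs $\dots\subset\NNN_{1/3}\subset\NNN_{1/2}\subset\NNN_1$.
Local contractibility of $H(M)$ and an induction over skeleta give, for each $k$ and $\eps$, a number $\delta$ such that
every map of a $k$-dimensional polyhedron into $\NNN_\delta$ is $\eps$-close to a map into $H(M)$. Thus the sequence
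stabilizes in each dimension separately.

Our strategy comes from Smrekar's study \cite{smrekar} of function spaces as inverse limits. He showed that if the
limit of a sequence of fibrations between CW type spaces has CW type, then the sequence stabilizes
\emph{uniformly} in all dimensions, and phantom phenomena disappear \cite[\S1.4]{smrekar}. He then used torsion in the
homotopy groups of spheres to violate uniformity \cite[\S3.3]{smrekar}. The bonds of our sequence are not fibrations, so his
theorems do not apply as they stand, but the plan does. We show that $\delta$ cannot be chosen independently of $k$.
The failure is recorded by a phantom class, which comes from the first $5$-torsion in the homotopy groups of $S^3$.

That such torsion survives in infinite-dimensional compacta goes back to Adams \cite{adams} and
D.~S.~Kahn \cite{kahn}. Taylor \cite{taylor} used it to construct a cell-like map that is not a shape equivalence; see also
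Daverman and Walsh \cite{daverman-walsh}. The difficulty here is that we need a family of cell-like maps whose source
and target are one \emph{fixed} manifold. To achieve this we spread the phenomenon over a whole arc of point inverses.
This calls for a family of nullhomotopic maps that can be cut in two indefinitely.

We make no claim about dimensions $3$ to $11$, nor about the ANR property of $H(M)$ itself in finite dimensions.

\section*{Overview of results}

In \S\ref{divisible} we construct a family of nullhomotopic self-maps $u_x$ of $S^3$, parametrized by a Moore space $X$,
such that a composite of two members is again a member, up to homotopy. Its degree $\xi\in K^0(X)$ remains nonzero
on the compactum $C$ of all infinite binary factorizations.

In \S\ref{chains} we realize these factorizations by chains of solid tori in the disk $D^{11}$, indexed by the dyadic intervals.
The chains define functions on $D^{11}$, parametrized by $C$, each of which is a limit of topologically standard functions
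(Proposition~\ref{functions}). As an example we answer a question of Dranishnikov \cite{dranishnikov} on completely regular maps.

In \S\ref{not_anr} we turn these functions into elements of $\Hb(M)$ and answer the two questions above
(Theorem~\ref{main}). Corollary~\ref{nonuniform} states the failure of uniformity.

The elements of \S\ref{not_anr} are supported in a chart, so they carry no global information. In \S\ref{circle} we close the arc up to a
circle and prove that $\CE(S^1\times Q)$ does not have CW type (Theorem~\ref{not_cw}).

\section*{Conventions and basic tools}

A space has \emph{CW type} if it is homotopy equivalent to a CW complex. Every ANR has CW type, and
open subsets and finite products of ANRs are ANRs. Polyhedra are compact, and $Q=[-1,1]^\infty$.
We write $K^*$ for complex $K$-theory of compact spaces.

A \emph{family} of maps $Y\to Z$ parametrized by $P$ is a map $P\times Y\to Z$. We speak of a family of homeomorphisms, or of open embeddings,
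if the induced map $P\times Y\to P\times Z$ is a homeomorphism, respectively an open embedding.

A nonempty compactum is \emph{cell-like} if, when embedded in an ANR, it contracts in each of its neighbourhoods. This property is homotopy invariant.
A map is cell-like if all its point inverses are.

\begin{thm}\label{ce}
Let $f\colon Y\to Z$ be a map of compact ANRs.
\begin{enumerate}
\item If $f$ is a uniform limit of homeomorphisms, it is cell-like (see Lacher \cite{lacher}).
\item If $f$ is cell-like, then $f^{-1}(U)\to U$ is a homotopy equivalence for each open $U\subset Z$ (Haver \cite{haver2}).
\item If $f$ is cell-like and $Y$, $Z$ are Hilbert cube manifolds, then $f$ is a uniform limit of homeomorphisms (Chapman \cite{chapman}).\qed
\end{enumerate}
\end{thm}

\begin{cor}\label{weak}
For a compact Hilbert cube manifold $M$, the inclusion $H(M)\to\CE(M)$ is a weak homotopy equivalence.
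\end{cor}

\begin{proof}
The group $H(M)$ is dense in $\CE(M)$. It is locally contractible by \cite{ferry}, and uniformly so because right
translations are isometries. By Eilenberg and Wilder \cite{eilenberg-wilder}, the inclusion of a dense subspace of a metric space
is a weak equivalence if the subspace is uniformly locally $k$-connected for all $k$.
\end{proof}

\begin{thm}[Stasheff \cite{stasheff}, see also Sch\"on \cite{schon}]\label{stasheff}
The total space of a fibre bundle over a polyhedron has CW type if the fibre has.\qed
\end{thm}

Our obstruction to CW type takes the following form.

\begin{defn}
Let $X$ be a polyhedron, $\xi\in K^0(X)$, and $\pi\colon Z\to X$ a map. We say that $\xi$ is \emph{phantom on $Z$} if
$(\pi g)^*\xi=0$ for every map $g$ of a polyhedron into $Z$.
\end{defn}

\begin{lem}\label{phantom}
If $\xi$ is phantom on $Z$, and $(\pi g)^*\xi\neq0$ for some map $g$ of a compactum into $Z$, then $Z$ does not have CW type.
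\end{lem}

\begin{proof}
A map of a compactum into a space of CW type factors up to homotopy through a polyhedron.
\end{proof}

Let $v\colon P\times S^k\to S^k$ be a family with $P$ compact. The $K^*(P)$-module $K^*(P\times S^k)$ is free on $1$ and a
generator $\beta$ of $\tilde K^*(S^k)$. We define the \emph{degree} $\deg v\in K^0(P)$ by
\[ v^*\beta\equiv(\deg v)\,\beta \pmod{K^*(P)}. \]
The degree is natural in $P$, invariant under homotopy and suspension, and multiplicative under composition of families.
It vanishes if $v$ is homotopic to a map that factors through the projection to $P$.

In \S\ref{circle} we also need the parametrized fixed point index.

\begin{thm}[Dold \cite{dold}]\label{dold}
Let $E\to P$ be a bundle of finite-dimensional manifolds, possibly with boundary, over a polyhedron. To a fibre preserving
map $g\colon V\to E$, defined on an open subset $V\subset E$ and with compact fixed point set, one can assign an index $I(g)\in K^0(P)$
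with the following properties.
\begin{enumerate}
\item $I(g)$ depends only on $g$ near its fixed point set. It is invariant under fibre preserving homotopies whose
fixed points stay in a compact set.
\item If $g$ factors through a section $P\to V$, then $I(g)=1$.
\item If $g$ takes its values in a subbundle $E'\subset V$ of compact manifolds, then $I(g)=I(g|_{E'})$.
\item If $V=E=P\times F$ with $F$ compact and $K^*(F)$ free, then $I(g)$ is the Lefschetz trace of $g^*$ on the
$K^*(P)$-module $K^*(E)$.\qed
\end{enumerate}
\end{thm}

\section{An infinitely divisible family of nullhomotopic maps}\label{divisible}

Let $X=S^7\cup_5e^8$ be the mod $5$ Moore space. The aim of this section is to prove

\begin{prop}\label{family}
There exist a family of nullhomotopic maps $u_x\colon S^3\to S^3$, $x\in X$, and a map $\mu\colon X\times X\to X$ such that
\begin{enumerate}
\item the families $u_{\mu(x,y)}$ and $u_x\circ u_y$, parametrized by $X\times X$, are homotopic;
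\item for $\xi=\deg u$, the external power $\xi\times\dots\times\xi\in K^0(X^m)$ is nonzero for every $m\geqslant1$.
\end{enumerate}
\end{prop}

We first draw the consequence that we need. Let $w$ range over finite words in the letters $0$ and $1$, the empty word included. Set
\[ C=\Big\{c=(c_w)\in\prod_wX\;\Big|\;c_w=\mu(c_{w1},c_{w0})\text{ for all }w\Big\}, \]
and define $z\colon C\to X$ by $z(c)=c_\emptyset$.

\begin{cor}\label{survives}
The class $z^*\xi\in K^0(C)$ is nonzero.
\end{cor}

\begin{proof}
The compactum $C$ is the limit of the sequence $X\leftarrow X^2\leftarrow X^4\leftarrow\cdots$, whose bonds are powers of $\mu$.
By (i) we have $\mu^*\xi=\xi\times\xi$. Hence $\xi$ pulls back to an external power on each term, and this is nonzero by (ii).
Finally, $K^0(C)$ is the direct limit of the groups $K^0(X^{2^j})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{family}]
The group $\pi_{10}(S^3)$ contains an element $\alpha_1$ of order $5$ which is detected by the Steenrod power $P^1$ (see Toda \cite{toda}).
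Consequently $\Sigma\alpha_1$ has nonzero complex $e$-invariant (Adams \cite[\S8]{adams}). Extend $\alpha_1$ to a pointed map
\[ \hat u\colon X\wedge S^3=S^{10}\cup_5e^{11}\longrightarrow S^3, \]
and put $u_x(q)=\hat u(x\wedge q)$. The base point of the connected space $X$ gives the constant map. So every $u_x$ is
nullhomotopic, and $\xi$ lies in $\tilde K^0(X)\cong\ZZ/5$.

Suppose $\xi=0$. Then $\Sigma\hat u$ kills the generator of $\tilde K^0(S^4)$, which therefore extends over the mapping cone
$S^4\cup e^{12}\cup_5e^{13}$. This cone has no rational cohomology in degree $12$. The restriction of the extension to
$S^4\cup_{\Sigma\alpha_1}e^{12}$ thus has vanishing Chern character in degree $12$. This means that the $e$-invariant is zero, a contradiction.
Hence $\xi$ generates $\tilde K^0(X)$.

The identity of $X$ has order $5$, so $5$ annihilates $\tilde K^0(X^{\wedge m})$. By the K\"unneth theorem of Atiyah \cite{atiyah}, the product
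\[ \tilde K^0(X^{\wedge m})\cong\tilde K^0(X^{\wedge m})\otimes\tilde K^0(X)\longrightarrow\tilde K^0(X^{\wedge(m+1)}) \]
is injective. Since $\tilde K^0(X^{\wedge m})$ injects into $K^0(X^m)$, statement (ii) follows by induction.

For (i) we use the argument behind the commutation formula of Barratt and Hilton \cite{barratt-hilton}. Write
$X=X'\wedge S^1\wedge S^3$ with $X'=S^3\cup_5e^4$, and define
\[ \mu(x'\wedge t\wedge a,\,y)=x'\wedge t\wedge u_y(a). \]
For $x=x'\wedge t\wedge a$ we have
\[ u_{\mu(x,y)}(q)=\hat u\big(x'\wedge t\wedge u_y(a)\wedge q\big),\qquad
   u_xu_y(q)=\hat u\big(x'\wedge t\wedge a\wedge u_y(q)\big). \]
View $S^1\wedge S^3\wedge S^3$ as the one-point compactification of $\RR\times\RR^3\times\RR^3$. The linear map
$R(t,a,q)=(-t,q,a)$ has determinant $1$, and it conjugates $\id\wedge u_y\wedge\id$ to $\id\wedge\id\wedge u_y$.
Conjugating by a path from the identity to $R$ in $SO(7)$ gives the required homotopy, continuously in $x$ and $y$.
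\end{proof}

\section{Dense chains of solid tori}\label{chains}

Regard $S^3$ as the group of unit quaternions in $\HH$. Let
\[ T=S^3\times\HH\times\HH,\qquad N=\{(q,a,b)\in T\mid |a|^2+|b|^2\leqslant1\}, \]
and let $\pi\colon T\to S^3$ be the projection. Define a homeomorphism $\lambda\colon T\to\Int N$ by
$\lambda(q,v)=(q,v/(1+|v|))$, where $v=(a,b)$. We fix an embedding of $N\cong S^3\times D^8$ in the interior of the unit disk
$D^{11}$, and treat it as an inclusion.

For $b\in\HH$ let $\nu(b)=(1+\operatorname{Im}b)/|1+\operatorname{Im}b|$. The formula
\[ e_x(q,a,b)=\big(u_x(q)\,\nu(b),\;\exp(\operatorname{Re}b)\,q,\;a\big) \]
defines a family of open embeddings $e_x\colon T\to T$, $x\in X$. Indeed, the second coordinate determines $q$ and $\operatorname{Re}b$,
and then the first determines $\operatorname{Im}b$. We set
\[ A_x=e_x(N),\qquad i_x=\lambda\circ e_x|_N\colon N\to\Int N,\qquad j_x(q)=i_x(q,0,0). \]
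Note that $\pi\circ j_x=u_x$.

\begin{prop}\label{functions}
There is a family of functions $\sigma_c\colon D^{11}\to[0,1]$, $c\in C$, such that
\begin{enumerate}
\item $\sigma_c=0$ on $i_{z(c)}(N)$, and $\sigma_c=1$ outside $\Int N$;
\item each $\sigma_c$ is a uniform limit of functions $v\mapsto|h(v)|$, where $h$ is a homeomorphism of $D^{11}$
fixing the boundary.
\end{enumerate}
\end{prop}

\begin{cor}\label{cellular}
For $0\leqslant t<1$ the set $\{\sigma_c\leqslant t\}$ has arbitrarily small neighbourhoods which are closed $11$-balls. In particular it is cell-like.
\end{cor}

\begin{proof}
If $|h|$ is $\eps$-close to $\sigma_c$ and $t+2\eps<1$, then the ball $\{|h|\leqslant t+2\eps\}$ is a neighbourhood of
$\{\sigma_c\leqslant t\}$ contained in $\{\sigma_c\leqslant t+3\eps\}$.
\end{proof}

The proof of the proposition needs two lemmas. For a map $\alpha\colon S^3\to S^3$ let
$\Gamma(\alpha)=\{(\alpha(q),q,0)\mid q\in S^3\}\subset T$. Thus $A_x$ is a tubular neighbourhood of $\Gamma(u_x)=e_x(S^3\times0\times0)$.

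\begin{lem}\label{moves}
Let $P$ be a compactum.
\begin{enumerate}
\item If $\alpha^0_p$ and $\alpha^1_p$, $p\in P$, are homotopic families of self-maps of $S^3$, then there is a family of
homeomorphisms of $T$ taking $\Gamma(\alpha^0_p)$ to $\Gamma(\alpha^1_p)$.
\item Let $x\colon P\to X$ be a map, and let $O\subset P\times T$ be an open set whose slices $O_p$ contain $\Gamma(u_{x(p)})$.
Then there is a family of homeomorphisms $k_p$ of $T$ with $A_{x(p)}\subset k_p(O_p)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\alpha_p^r$ be a homotopy. Define $\theta_p\colon\HH\to S^3$ by
$\theta_p(rq)=\alpha_p^{\min(r,1)}(q)\,\alpha_p^0(q)^{-1}$ for $r\geqslant0$ and $q\in S^3$. Take the homeomorphism
$(q,a,b)\mapsto(\theta_p(a)q,a,b)$.

(ii) By compactness there is $\eta\in(0,1)$ such that $e_{x(p)}$ maps $N_\eta=\{|(a,b)|\leqslant\eta\}$ into $O_p$ for all $p$.
Let $k$ be a compactly supported radial homeomorphism of $T$ taking $N_\eta$ onto $N$. Let $k_p$ be $e_{x(p)}\,k\,e_{x(p)}^{-1}$ on
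the image of $e_{x(p)}$, and the identity elsewhere.
\end{proof}

\begin{lem}\label{halving}
\begin{enumerate}
\item Each $A_x$ lies in the interior of a closed $11$-ball in $T$ with bicollared boundary.
\item There is a family of homeomorphisms $g_{x,y}$ of $T$, $(x,y)\in X\times X$, with
\[ A_{\mu(x,y)}\subset g_{x,y}\,e_x\,\lambda(A_y). \]
\end{enumerate}
\end{lem}

\begin{proof}
(i) The graph of the constant map $1$ lies in $(S^3\setminus\{-1\})\times\HH\times\HH\cong\RR^{11}$. Since $u_x$ is nullhomotopic,
the two parts of Lemma~\ref{moves} show that first $\Gamma(u_x)$, and then $A_x$, lie in an open subset of $T$ homeomorphic
to $\RR^{11}$. Take a large round ball in it.

(ii) We compute
\[ e_x\lambda\big(u_y(q),q,0\big)=e_x\big(u_y(q),q/2,0\big)=\big(u_xu_y(q),\,u_y(q),\,q/2\big). \]
Extend $u_y$ over $\HH$ by $\bar u_y(rq)=r\,u_y(q)$. The shear
\[ (q,a,b)\longmapsto\big(q,\;2b,\;a-\bar u_y(2b)\big) \]
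is a homeomorphism of $T$, and it takes the point just computed to $(u_xu_y(q),q,0)$. So it takes $e_x\lambda(\Gamma(u_y))$ onto
$\Gamma(u_xu_y)$. Follow it by the homeomorphism given by Lemma~\ref{moves}(i) and Proposition~\ref{family}(i). We obtain
a family of homeomorphisms $g'_{x,y}$ for which the open set $g'_{x,y}e_x\lambda(\Int A_y)$ contains $\Gamma(u_{\mu(x,y)})$. Now apply
Lemma~\ref{moves}(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{functions}]
For each word $w$ we define a family of open embeddings $\psi_w\colon T\to\Int N$, parametrized by $c\in C$. We start with
$\psi_\emptyset=\lambda$ and put
\[ \psi_{w1}=\psi_w\circ g_{c_{w1},c_{w0}},\qquad \psi_{w0}=\psi_{w1}\circ e_{c_{w1}}\circ\lambda. \]
Let $U_w=\psi_w(T)$ and $F_w=\psi_w(A_{c_w})$. As $c$ varies, the sets $U_w$ sweep out an open subset of $C\times D^{11}$, and the sets $F_w$ a
closed one. Lemma~\ref{halving}(ii) and the inclusion $e_x\lambda(T)\subset A_x$ give
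\begin{equation*}\tag{$*$}
F_w\subset F_{w0}\subset U_{w0}\subset F_{w1}\subset U_{w1}=U_w.
\end{equation*}
Let $w_1,\dots,w_{2^j}$ be the words of length $j$ in lexicographic order. Induction on $j$ yields
\begin{equation*}\tag{$**$}
F_{w_1}\subset U_{w_1}\subset F_{w_2}\subset U_{w_2}\subset\dots\subset U_{w_{2^j}}.
\end{equation*}

We proceed as in Urysohn's lemma. Define functions on $C\times D^{11}$ by
\[ \sigma^-_j(c,v)=2^{-j}\,\#\{m\mid v\notin U_{w_m}\},\qquad \sigma^+_j(c,v)=2^{-j}\,\#\{m\mid v\notin F_{w_m}\}. \]
By ($*$) we have $\sigma^-_j\leqslant\sigma^-_{j+1}\leqslant\sigma^+_{j+1}\leqslant\sigma^+_j$, and by ($**$) we have
$\sigma^+_j-\sigma^-_j\leqslant2^{-j}$. So both sequences converge uniformly to one function $\sigma$.
It is continuous, because the $\sigma_j^-$ are upper and the $\sigma_j^+$ lower semicontinuous.
The inequalities $\sigma_0^-\leqslant\sigma\leqslant\sigma_0^+$ give (i).

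For (ii) fix $c$ and $j$. Lemma~\ref{halving}(i) provides closed balls $B_m$ with bicollared boundary such that
$F_{w_m}\subset\Int B_m$ and $B_m\subset U_{w_m}$. By ($**$), each ball lies in the interior of the next, and the last one lies in the
interior of $D^{11}$. By Kirby's annulus theorem \cite{kirby}, the shells between consecutive boundary spheres are homeomorphic to
$S^{10}\times[0,1]$. Working inwards from $\partial D^{11}$, and coning at the last step, we get a homeomorphism $h$ of $D^{11}$ which
fixes the boundary and takes $B_m$ to the concentric ball of radius $(m-\frac12)2^{-j}$.

Suppose $v$ lies outside exactly $k$ of the balls. Then $\sigma_j^-(c,v)\leqslant k2^{-j}\leqslant\sigma_j^+(c,v)$. So both $\sigma_c(v)$ and $|h(v)|$
are within $2^{-j}$ of $k2^{-j}$, and they differ by at most $2^{1-j}$.
\end{proof}

\begin{example}
A map of compacta is \emph{completely regular} if for each point $b$ of the base and each $\eps>0$, the fibre over $b$ can be carried to every
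sufficiently close fibre by a homeomorphism that moves points less than $\eps$. By Dyer and Hamstrom \cite{dyer-hamstrom}, such a map is locally
trivial if the fibre is a compact manifold and the base is finite-dimensional. Dranishnikov \cite{dranishnikov} asked whether
it is a Hurewicz fibration for an arbitrary base. It need not be.

Embed $C$ as a proper subset of $Q$, and $D^{11}$ in $S^{11}$. Let $Z_c=\sigma_c^{-1}(0)$ and $Z=\bigcup_c\{c\}\times Z_c$. Form the compactum $E$ from
$Q\times S^{11}$ by collapsing each $\{c\}\times Z_c$ to a point.

The projection $E\to Q$ is completely regular with fibre $S^{11}$. This is clear off $C$. Given $c\in C$, Corollary~\ref{cellular} provides a ball
neighbourhood $B$ of $Z_c$ and a neighbourhood $V$ of $c$ in $Q$ such that $V\times B$ has small image in $E$, and $Z_{c'}\subset\Int B$ for $c'\in V\cap C$.
By Brown's theorem on cellular sets \cite{brown}, each $S^{11}/Z_{c'}$ is homeomorphic to $S^{11}$ by a map which is the identity outside $B$.
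For small $V$ these maps give small homeomorphisms between the fibres over $V$.

Suppose that $E\to Q$ is a Hurewicz fibration. Then the inclusion of a fibre off $C$ is a homotopy equivalence, and hence so is $Q\times S^{11}\to E$.
Since $(Q\times S^{11},Z)\to(E,C)$ is a relative homeomorphism, $K^*(C)\to K^*(Z)$ is bijective. In particular, $\pi^*\beta\in K^*(Z)$ comes from $C$.
Restricting to the spheres $j_{z(c)}(S^3)\subset Z_c$ gives $z^*\xi=0$, contrary to Corollary~\ref{survives}.\qed
\end{example}

\section{The closure of the homeomorphism group is not an ANR}\label{not_anr}

\begin{thm}\label{main}
Let $M$ be a nonempty compact Hilbert cube manifold, or a nonempty compact manifold of dimension at least $12$.
\begin{enumerate}
\item Neither $\Hb(M)$ nor $\CE(M)$ is an ANR.
\item There is $\eps>0$ such that no map $\Hb(M)\to H(M)$ is $\eps$-close to the identity.
\end{enumerate}
For a manifold with boundary, the same holds for the corresponding spaces of maps fixing the boundary.
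\end{thm}

\begin{cor}\label{nonuniform}
For $M$ as above there is $\eps>0$ such that, for every $\delta>0$, some map of a polyhedron into $\NNN_\delta$ is not $\eps$-close
to any map into $H(M)$.
\end{cor}

Both are deduced from the following local model.

\begin{prop}\label{model}
For each $n\geqslant12$ there exist a family of maps $f_c\colon\RR^n\to\RR^n$, $c\in C$, an open ball $O$ about the origin,
an open set $W\subset\RR^n$, a map $\varphi\colon W\to S^4$, and a family $J_x\colon S^4\to W$, $x\in X$, such that
\begin{enumerate}
\item the $f_c$ are uniform limits of homeomorphisms supported in one compact set;
\item $f_c\circ J_{z(c)}=0$ and $f_c^{-1}(\overline O)\subset W$ for all $c$;
\item $\deg(\varphi\circ J)=\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume first that $n=12$, and write points as $(v,s)\in\RR^{11}\times\RR$. Let
\[ \kappa(v,s)=\min\big\{1,\;\max\{0,\,|v|-1,\,|s|-1\}\big\}, \]
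and define
\[ \Psi_1(v,s)=\big(v,\;|v|+\kappa(v,s)(s-|v|)\big),\qquad\Psi_2(v,s)=\big(\kappa(v,s)\,v,\;s\big). \]
Replace $\kappa$ by $\max\{\kappa,\eta\}$ with $0<\eta<1$. Then the last coordinate of $\Psi_1$ becomes strictly increasing in $s$, and
the norm of the first coordinate of $\Psi_2$ becomes strictly increasing in $|v|$. So both maps become homeomorphisms, supported in the box
$\{|v|\leqslant2,\ |s|\leqslant2\}$. Hence $\Psi=\Psi_2\Psi_1$ is a uniform limit of homeomorphisms supported in this box. Observe that
\begin{equation*}\tag{$\dagger$}
\Psi(v,s)=(0,|v|)\ \text{ if }|v|\leqslant1,\ |s|\leqslant1,\qquad\Psi(v,s)\neq0\ \text{ if }|v|>1.
\end{equation*}

Write $\ell=1-|s|$, and let $\Delta=\{|v|\leqslant\ell\}$ be the double cone on $D^{11}$. Define
\[ f_c(v,s)=\big(0,\;\ell\,\sigma_c(v/\ell)\big)\ \text{ on }\Delta,\qquad f_c=\Psi\ \text{ outside }\Delta, \]
with value $0$ at the two vertices of $\Delta$. The formulas agree on $\partial\Delta$, so this is a continuous family.
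A homeomorphism $h$ of $D^{11}$ fixing the boundary suspends to the homeomorphism $\tilde h(v,s)=(\ell\,h(v/\ell),s)$ of $\Delta$,
which we extend by the identity. By ($\dagger$), the distance between $\Psi\tilde h$ and $f_c$ is at most the distance between $|h|$ and $\sigma_c$.
Thus (i) follows from Proposition~\ref{functions}(ii).

Let $W$ be the complement of the closed set
\[ G=\{(v,s)\mid |s|\leqslant\tfrac12,\ v/\ell\notin\Int N\}. \]
On $G\cap\Delta$ we have $f_c(v,s)=(0,\ell)\neq0$. On $G\setminus\Delta$ we have $v\neq0$, so $f_c=\Psi\neq0$ by ($\dagger$). The closed set
$f_c(G)$ therefore misses the origin, and it does not depend on $c$. Choose $O$ with $\overline O\cap f_c(G)=\emptyset$.

View $S^4$ as the unreduced suspension of $S^3$, with suspension coordinate in $[-1,1]$. Put
\[ J_x[q,s]=(\ell\,j_x(q),s),\qquad\varphi(v,s)=[\pi(v/\ell),2s]\ \text{ for }|s|\leqslant\tfrac12, \]
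and let $\varphi$ send the parts $s\geqslant\frac12$ and $s\leqslant-\frac12$ of $W$ to the two poles. Proposition~\ref{functions}(i) gives $f_cJ_{z(c)}=0$.
The family $\varphi J_x$ is homotopic to the suspension of $\pi j_x=u_x$. This proves (ii) and (iii).

To pass from $n$ to $n+1$, let $r(t)=\min\{1,\max\{0,2-|t|\}\}$, and replace $f_c$ by
\[ (y,t)\longmapsto\big(r(t)\,f_c(y/r(t)),\;t\big), \]
read as the identity where $r(t)=0$. The same formula applies to the approximating homeomorphisms. For $|t|\leqslant1$ the new map is $f_c\times\id$.
So we may use $W\times\RR$, the composite of $\varphi$ with the projection, the spheres $(J_x,0)$, and a sufficiently small ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The manifold $M$ contains an open subset of the form $\RR^n\times L$, where $n\geqslant12$ and $L$ is a point or $Q$.
(In the Hilbert cube case, take a basic open subset of a chart.) Extend $f_c\times\id_L$ to $M$ by the identity.
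We keep the names $f_c$, $O$, $W$, $\varphi$, $J_x$ for the resulting elements of $\Hb(M)$, for the sets $O\times L$ and $W\times L$, for $\varphi$ composed with
the projection, and for $J_x$ placed in a slice $\RR^n\times\{\mathrm{point}\}$. Note that $O$ is contractible.

Let $\EEE$ be any subspace of $\CE(M)$ containing all the $f_c$. By Theorem~\ref{ce}(i), this covers all the spaces in the statement. Consider the open subset
\[ \WWW=\{(x,f)\in X\times\EEE\mid fJ_x(S^4)\subset O,\ \ f(M\setminus W)\cap\overline O=\emptyset\} \]
of $X\times\EEE$. By Proposition~\ref{model}(ii), the formula $c\mapsto(z(c),f_c)$ defines a map $C\to\WWW$.

\emph{Claim.} Let $p\mapsto(x(p),f'_p)$ be a map of a compactum $P$ into $\WWW$. If $P$ is a polyhedron, or if all the $f'_p$ are homeomorphisms,
then $x^*\xi=0$.

To see this, define $F\colon P\times M\to P\times M$ by $F(p,y)=(p,f'_p(y))$, and set $E=F^{-1}(P\times O)$. In the first case $F$ is a cell-like map
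of compact ANRs, and in the second it is a homeomorphism. In both cases $F\colon E\to P\times O$ is a homotopy equivalence, by Theorem~\ref{ce}(ii) in the first.
Hence so is the projection $E\to P$.

The second condition in the definition of $\WWW$ gives $E\subset P\times W$. So $\varphi$ defines a map
$E\to S^4$, and this map factors up to homotopy through $P$. By the first condition, $(p,q)\mapsto(p,J_{x(p)}(q))$ is a map $P\times S^4\to E$ over $P$.
It follows that the family $\varphi J_{x(p)}$ has degree zero. Its degree is $x^*\xi$ by Proposition~\ref{model}(iii), and the claim is proved.

The first case of the claim says that $\xi$ is phantom on $\WWW$. By Corollary~\ref{survives} and Lemma~\ref{phantom}, $\WWW$ does not have CW type.
Therefore $\EEE$ is not an ANR.

For (ii) take $\EEE=\Hb(M)$. Since $C$ is compact, there is $\eps>0$ such that $(z(c),f)\in\WWW$ whenever $f\in\EEE$ is $\eps$-close to $f_c$.
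By the second case of the claim and Corollary~\ref{survives}, the family $f_c$ is not $\eps$-close to any family of homeomorphisms parametrized by $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nonuniform}]
Let $\eps$ be as in the last paragraph. Since $\NNN_\delta$ is an ANR, the map $c\mapsto f_c$ is $\eps/2$-close to a composite
$C\to P\to\NNN_\delta$ with $P$ a polyhedron. The second map is not $\eps/2$-close to any map into $H(M)$.
\end{proof}

\section{Cell-like maps of $S^1\times Q$}\label{circle}

\begin{thm}\label{not_cw}
For $M=S^1\times Q$, the space $\CE(M)=\Hb(M)$ does not have CW type.
\end{thm}

Since $H(M)$ is an ANR, Corollary~\ref{weak} gives

\begin{cor}
The inclusion $H(S^1\times Q)\to\CE(S^1\times Q)$ is a weak homotopy equivalence but not a homotopy equivalence.\qed
\end{cor}

We prove the theorem by constructing a bundle which becomes trivial over $C$ up to cell-like maps, but is nontrivial over every polyhedron on which $\xi$ survives.
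For $x\in X$ let
\[ Y_x=N\times[0,1]\big/\big((y,1)\sim(i_x(y),0)\big) \]
be the mapping torus of $i_x$. It is a compact manifold with boundary. Since $i_x$ is nullhomotopic, the second coordinate
$s\colon Y_x\to\RR/\ZZ=S^1$ is a homotopy equivalence. The same gluing in $X\times N\times[0,1]$ defines a space $Y$ over $X$ with fibres $Y_x$.

\begin{lem}\label{bundle}
The projection $Y\to X$ is locally trivial.
\end{lem}

\begin{proof}
Fix $x_0$. For $x$ near $x_0$ the map $q\mapsto u_x(q)u_{x_0}(q)^{-1}$ misses $-1$, so it has a principal logarithm $l_x\colon S^3\to\operatorname{Im}\HH$.
Choose a function $\chi\colon\HH\times\HH\to[0,1]$, with compact support in $\{a\neq0\}$, which equals $1$ on the projection of $A_{x_0}$. Then
\[ (q,a,b)\longmapsto\big(\exp\big(r\,\chi(a,b)\,l_x(a/|a|)\big)\,q,\;a,\;b\big),\qquad0\leqslant r\leqslant1, \]
is a compactly supported isotopy of $T$, and for $r=1$ it carries $e_{x_0}|_N$ to $e_x|_N$. Conjugating by $\lambda$ we get an isotopy $h_x^r$ of $N$,
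continuous in $x$, with $h_x^0=\id$ and $h_x^1i_{x_0}=i_x$. The maps $(y,s)\mapsto(h_x^{1-s}(y),s)$ form a family of homeomorphisms $Y_{x_0}\to Y_x$.
\end{proof}

\begin{lem}\label{height}
The formula $\rho_c(y,s)=\max\{\sigma_c(y),s\}$ defines a family of cell-like maps $\rho_c\colon Y_{z(c)}\to\RR/\ZZ$, $c\in C$.
\end{lem}

\begin{proof}
The value at $(y,1)$ is $1$, and the value at $(i_{z(c)}(y),0)$ is $0$. So $\rho_c$ is well defined. For $0<t<1$,
\[ \rho_c^{-1}(t)=\big(\{\sigma_c=t\}\times[0,t]\big)\cup\big(\{\sigma_c\leqslant t\}\times\{t\}\big). \]
Increasing $s$ deformation retracts this set onto $\{\sigma_c\leqslant t\}\times\{t\}$. The preimage of $0\in\RR/\ZZ$ is the union of
$\{\sigma_c=0\}\times\{0\}$, which contains the image of $N\times\{1\}$, and the cylinder $\{\sigma_c=1\}\times[0,1]$.
Increasing $s$ on the cylinder deformation retracts it onto $\{\sigma_c=0\}\times\{0\}$. Now apply Corollary~\ref{cellular}.
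\end{proof}

\begin{lem}\label{index}
Let $x\colon P\to X$ be a map of a polyhedron. If the bundle $x^*Y\times Q\to P$ is isomorphic to $P\times S^1\times Q\to P$, then $x^*\xi=0$.
\end{lem}

\begin{proof}
We may assume that $P$ is connected. Let $t\colon x^*Y\times Q\to S^1$ be the circle coordinate of a trivialization. Both $s$ and $t$ are
homotopy equivalences on the fibres. After composing the trivialization with a reflection and with a rotation depending on $p\in P$, we may therefore assume that $s$ and $t$ are homotopic.

Let $\tilde Y$ be the infinite cyclic cover of $x^*Y$ defined by $s$, and set $E=\tilde Y\times Q$. Lift $s$ and $t$ to real functions on $E$. A generating
covering transformation $\tau$ adds $1$ to both. Hence $|s-t|\leqslant d$ for some constant $d$. The trivialization lifts to coordinates
$(p,t,\omega)\in P\times\RR\times Q$ on $E$.

The two heights provide two ways of pushing the lower end of $E$ upwards. For $0\leqslant r\leqslant1$, let $R^r\colon E\to E$ fix the points with $s\geqslant0$, and move a point with $s<0$
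forward along the semiflow of the mapping torus for time $r|s|$, keeping its coordinate in the factor $Q$ of $\tilde Y\times Q$. Next let $b=-d-1$, and put
\[ R'(p,t,\omega)=\big(p,\;\max\{t,b\},\;\gamma(t)\,\omega\big), \]
where $\gamma\colon\RR\to[0,1]$ is continuous, equals $0$ for $t\leqslant b$, and equals $1$ for $t\geqslant b+1$. Then $R'$ is the identity on $\{s\geqslant0\}$.
Consider the fibre preserving homotopy
\[ g^r=R'\circ R^r\circ\tau^{-1}. \]
Each $g^r$ takes values in $\{s\geqslant b-d\}$, and equals $\tau^{-1}$ on $\{s\geqslant1\}$.

To apply Theorem~\ref{dold} we reduce to finite dimensions. Let $E_k=\tilde Y\times[-1,1]^k\times0\subset E$, and let $\pr_k\colon E\to E_k$ be the projection.
It preserves $s$. The function $t-s$ descends to the compactum $x^*Y\times Q$, so we can choose $k$ with $|t\circ\pr_k-t|<\frac12$.
Put $g_k^r=\pr_k\circ g^r|_{E_k}$. All fixed points of these maps lie in the compact set $\{b-d\leqslant s\leqslant1\}$. Hence $I(g_k^0)=I(g_k^1)$.

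We have $g^0=R'\tau^{-1}$. On $\{t\geqslant b+1\}$ this map lowers $t$ by $1$, so $g_k^0$ has no fixed points there. On the open set $\{t<b+1\}$,
the map $g_k^0$ factors through the section $p\mapsto\pr_k(p,b,0)$, which lies in that set. Thus $I(g_k^0)=1$.

We have $g^1=R^1\tau^{-1}$, because $R^1$ takes values in $\{s\geqslant0\}$. The open set $\{s<1\}$ contains all fixed points of $g_k^1$, and it is mapped into the level
\[ E_k\cap\{s=0\}=P\times N\times[-1,1]^k. \]
On this level $g_k^1$ is the family $i_{x(p)}\times\id$. Under the homotopy equivalence $\pi\colon N\to S^3$, it corresponds to $u_{x(p)}$.
Parts (iii) and (iv) of Theorem~\ref{dold} give $I(g_k^1)=1-x^*\xi$. Therefore $x^*\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{not_cw}]
By Lemma~\ref{height}, each $\rho_c\times\id_Q\colon Y_{z(c)}\times Q\to M$ is a cell-like map of Hilbert cube manifolds. By Theorem~\ref{ce}(iii) and
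Lemma~\ref{bundle}, $Y\times Q\to X$ is a bundle with fibre $M$.

Let $\CCC\to X$ be the associated bundle whose fibre over $x$ is the space of cell-like maps $Y_x\times Q\to M$. Let $\HHH\subset\CCC$ be the
subbundle of homeomorphisms. The fibres are homeomorphic to $\CE(M)$ and $H(M)$, so $\HHH\to\CCC$ is a weak equivalence by Corollary~\ref{weak}.
Hence a map of a polyhedron $P$ into $\CCC$ can be deformed into $\HHH$. A map $P\to\HHH$ trivializes the pullback of $Y\times Q$ to $P$.
By Lemma~\ref{index}, $\xi$ is phantom on $\CCC$.

On the other hand, $c\mapsto\rho_c\times\id_Q$ is a map $C\to\CCC$ which covers $z\colon C\to X$. By Corollary~\ref{survives} and Lemma~\ref{phantom},
$\CCC$ does not have CW type. By Theorem~\ref{stasheff}, neither does its fibre $\CE(M)$.
\end{proof}

\end{document}
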